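# Guaranteed polylogarithmic point location in dynamic three-dimensional subdivisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a triangulation of a convex domain in $\mathbb R^3$ with $n$ tetrahedra, we present a deterministic point location structure that uses $O(n\log^3 n)$ space and answers every query in $O(\log^4 n)$ time. An update that removes and adds $k$ tetrahedra takes $O(k\log^5 n)$ amortized time. Coordinates are arbitrary reals, and nothing is assumed about the shapes of the tetrahedra, their depth order, or the order of the updates. The result extends to convex subdivisions. Polylogarithmic query and update times have been known in the plane for more than three decades; to our knowledge these are the first such bounds in space. The method is a binary search for the value of a continuous *slope function*, in which each step is a ray shooting query among objects with only two slopes. It also gives near-linear space and polylogarithmic query time for acyclic subdivisions of $\mathbb R^4$, which include all Voronoi diagrams.

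## 1 Introduction

The point location problem asks us to store a subdivision so that the cell containing a query point $q$ can be found quickly. In the dynamic version, the subdivision is modified between queries. This is the usual situation in mesh generation and adaptive simulation, where a tetrahedral mesh is refined, flipped and smoothed while points are being located in it.

For planar maps, Hemmer, Kleinbort and Halperin [11] showed how to give the trapezoidal search structure worst-case guarantees on space and query time at no extra asymptotic cost. They count its ability to handle changing scenes among its main advantages. We ask for guarantees of this kind one dimension higher: near-linear space and a fast answer to every query, in every convex subdivision, after every sequence of updates.

### 1.1 Previous Work

In the plane, the static problem is solved with linear space and logarithmic query time, for instance by Kirkpatrick's hierarchy [12] or by the randomized incremental method of Mulmuley [17] and Seidel [23] with the guarantees of [11]. The dynamic problem is also well understood. Preparata and Tamassia [21] obtained $O(\log^2 n)$ time per operation for monotone subdivisions, and Cheng and Janardan [6] treated all connected subdivisions. Later improvements, including those of Chan and Nekrich [4], led to Nekrich's structure with logarithmic query and update time [19].

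In three dimensions, the known general solutions are static. Chazelle [5] obtained $O(\log^2 n)$ query time for subdivisions whose cells have an acyclic vertical order. Preparata and Tamassia [22] removed that assumption, using $O(n\log^2 n)$ space, and Goodrich and Tamassia [10] reduced the space to $O(n\log n)$. The last two structures sweep a plane through the subdivision and record the history of a dynamic planar structure. An update in space alters that history in the middle, which they do not support.

The usual planar route to dynamization is blocked as well. Segments that cross a vertical slab are totally ordered, so any subset of a planar map can be searched on its own. Disjoint tetrahedra can be long and thin, point in unrelated directions, and overlap cyclically. If one treats them as unrelated simplices, dynamic partition trees [14] give a query time of about $n^{2/3}$ with near-linear space. Faster dynamic methods exist for special inputs, such as axis-parallel boxes, hyperplane arrangements [18], and Delaunay triangulations under randomness assumptions [8]. We are not aware of polylogarithmic bounds for general triangulations.

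In four dimensions we are not aware of a near-linear structure with polylogarithmic query time even for static Voronoi diagrams of real points. For $m$ sites, Clarkson [7] achieves logarithmic query time with $O(m^{2+\varepsilon})$ space, even when the diagram has linear size. The diagram itself can be constructed in output-sensitive time [1, 16]. Snoeyink [24] surveys the area.

### Contribution

We show that dynamic point location in space takes polylogarithmic time per operation (Theorem 9).

The new ingredient appears in Section 3. We define a continuous function $u$ on the vertical line through the query point. Its value is the slope of a canonical segment through the point, inside the tetrahedron that contains it. The part of a tetrahedron where $u$ lies in a suitable interval $(\alpha,\beta)$ projects to at most three trapezoids with sides of slopes $\alpha$ and $\beta$ only. Section 4 shows that ray shooting among objects of this kind is easy. Section 5 combines the two facts. Although we cannot evaluate $u(q)$ before locating $q$, ray shooting and the intermediate value theorem let us compare $u(q)$ with a threshold. A binary search over the thresholds then finds the tetrahedron.

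The structure never uses adjacencies between tetrahedra to navigate, which is why it is easy to update. For the same reason, many triangulations can share one structure, and Section 6 uses this in four dimensions. Section 7 lists open problems. The appendices contain a standard analysis of segment trees and the treatment of degenerate input.

The tools in Section 4 are classical: multi-level segment trees [2], the use of few fixed orientations for ray shooting and visibility [3], and a priority search [15] in the manner of Cheng and Janardan [6]. Section 6 starts from the separating surfaces of Lee and Preparata [13] and Chazelle [5].

## 2 Preliminaries

### 2.1 Definitions

A *triangulation* $\mathcal T$ is a finite set of closed tetrahedra in $\mathbb R^3$, any two of which are disjoint or meet in a common face. We require their union, the *domain*, to be convex. An *update of size $k$* removes some tetrahedra and then adds others, $k$ in total, so that the result is again a triangulation. The domain may change. Throughout, $n$ is an upper bound on the number of tetrahedra.

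A query reports a tetrahedron containing $q$, or that there is none. The vertex, edge or triangle containing $q$, if any, can then be read off in constant time. We work on the real RAM.

The coordinates are $x,y,z$, the $z$-axis is vertical, and $\pi$ is the projection to the $xy$-plane. For a real number $\theta$, put
$$\ell_\theta=y-\theta x,$$
regarded as a function both on space and on the plane. A segment whose endpoints differ in $x$ has *slope* $\theta$ if $\ell_\theta$ is constant on it. Thus a tetrahedron has six *edge slopes*.

We assume that distinct vertices have distinct $x$-coordinates. We also assume that the query point is *generic*: it avoids the finitely many planes that occur in our constructions. These are the planes of the triangles, the planes $x=x(v)$ through vertices $v$, and the vertical planes through the boundaries of the planar regions that we store. Appendix B removes both assumptions.

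### 2.2 Segment Trees

We use one kind of search tree at several levels. Suppose that each of at most $n$ objects carries at least one and at most a constant number of real *keys*.

Every node $w$ of a *segment tree* has an open interval $J_w$, which is $\mathbb R$ at the root. Let $C_w$ be the set of objects with a key in $J_w$. If $C_w$ is empty, then $w$ is a leaf. Otherwise $w$ has a *split value* $\theta_w\in J_w$, and the two components of $J_w\setminus\{\theta_w\}$ are the intervals of its children. For a node $w$ with parent $w'$, let
$$K_w=C_{w'}\setminus C_w .$$
The sets $C_w$ shrink along every path from the root, which gives the following property.

> $(*)$ For every node $w$, each object belongs either to $C_w$ or to $K_{w'}$ for exactly one node $w'$ on the path from the root to $w$, possibly $w$ itself.

A node may store a secondary structure for $K_w$ that depends on $J_w$, and one for $C_w$ that depends on $J_w$ and $\theta_w$. The next lemma is an instance of partial rebuilding [20]. Its proof is in Appendix A.

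**Lemma 1.** *A segment tree of depth $O(\log n)$ can be maintained under insertions and deletions of objects. Suppose that the secondary structures need space $S\ge1$ and construction time $B\ge\log n$ per object, and amortized update time $U\ge \log n$. Then the tree needs space $O(S\log n)$ and construction time $O(B\log n)$ per object, and amortized update time $O(U\log n+B\log^2 n)$.*

## 3 The Slope Function of a Triangulation

It helps to think of $x$ as time. The cross-section of $\mathcal T$ at a given time is a planar subdivision whose vertices move with constant velocities. The $y$-velocity of such a vertex is the slope of the corresponding edge of $\mathcal T$. We extend this velocity to the whole cross-section.

**Definition 2.** Let $p$ be a point of a tetrahedron $\sigma$ such that $x(p)$ is not the $x$-coordinate of a vertex. Write $p=\sum_v\lambda_v v$ in barycentric coordinates, and put
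$$p^-=\frac{\sum_{x(v)<x(p)}\lambda_v v}{\sum_{x(v)<x(p)}\lambda_v},\qquad p^+=\frac{\sum_{x(v)>x(p)}\lambda_v v}{\sum_{x(v)>x(p)}\lambda_v}.$$
The *slope function* $u(p)$ is the slope of the segment $p^-p^+$.

Both denominators are positive, since $x(p)=\sum_v\lambda_v x(v)$. Moreover $x(p^-)<x(p)<x(p^+)$, and $p$ lies on the segment $p^-p^+$. Given any simplex of $\mathcal T$ that contains $p$, we can compute $u(p)$ in constant time.

**Observation 3.** *The value $u(p)$ does not depend on the choice of $\sigma$. If a plane $x=t$ contains no vertex, then $u$ is continuous on the part of the domain in this plane.*

*Proof.* The nonzero barycentric coordinates of $p$ depend only on the smallest face containing $p$, and this face is the same in every tetrahedron containing $p$. Within the plane $x=t$, the formula for $u$ is continuous on each of finitely many closed tetrahedra, and the values agree where these meet. ∎

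We next describe the vertical lines on which $u$ takes a value in a given range inside a given tetrahedron.

**Definition 4.** An *$(\alpha,\beta)$-trapezoid* is a planar set of the form
$$\{\,x_1\le x\le x_2,\quad \ell_\gamma\ge c,\quad \ell_{\gamma'}\le c'\,\},\qquad \gamma,\gamma'\in\{\alpha,\beta\}.$$
It may degenerate to a triangle or a segment.

**Lemma 5.** *Let $\sigma$ be a tetrahedron. Let $J$ be either a single value $\alpha=\beta$, or an open interval $(\alpha,\beta)$ that contains no edge slope of $\sigma$. In constant time one can compute a set $\Phi(\sigma,J)$, the union of at most three $(\alpha,\beta)$-trapezoids with disjoint interiors, such that*

1. *$\Phi(\sigma,J)\subseteq\pi(\sigma)$;*
2. *if $p\in\sigma$ and $u(p)\in J$, then $\pi(p)\in\Phi(\sigma,J)$.*

*If $J$ is unbounded, then $\Phi(\sigma,J)$ is empty.*

*Proof.* Let $v_1,\dots,v_4$ be the vertices in order of $x$. We construct at most one trapezoid for each of the three strips $x(v_i)<x<x(v_{i+1})$. Fix $i$, and let
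$$L=\operatorname{conv}\{v_1,\dots,v_i\},\qquad R=\operatorname{conv}\{v_{i+1},\dots,v_4\}.$$

Barycentric coordinates are unique. Hence every point $p\in\sigma$ over the strip lies on exactly one segment from $L$ to $R$, namely $p^-p^+$. Every segment from $L$ to $R$ crosses the entire strip. So a point $(x,y)$ of the strip is the projection of some $p\in\sigma$ with $u(p)=\theta$ if and only if
$$y-\theta x\ \in\ \ell_\theta(L)\cap\ell_\theta(R). \tag{1}$$
Both $\ell_\theta(L)$ and $\ell_\theta(R)$ are closed intervals whose endpoints are values of $\ell_\theta$ at vertices. If $J=\{\theta\}$, the closure of the set defined by (1) is therefore empty or a $(\theta,\theta)$-trapezoid, and we are done.

Now let $J=(\alpha,\beta)$. Two vertices have the same value of $\ell_\theta$ only when $\theta$ is the slope of the edge joining them. So the order of the four values $\ell_\theta(v_j)$ is the same for all $\theta\in J$. It follows that either the intersection in (1) is empty throughout $J$, or there are vertices $v,v'$, possibly equal, such that it equals $[\ell_\theta(v),\ell_\theta(v')]$ throughout $J$.

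For large $|\theta|$, the function $\ell_\theta$ orders the vertices by $x$ or in reverse, so it separates $L$ from $R$. Thus the intersection is empty throughout $J$ when $J$ is unbounded.

In the remaining case, fix $x$ in the strip. The values $y$ that satisfy (1) for some $\theta\in J$ form the set
$$\bigcup_{\theta\in J}\Big[\,y(v)+\theta\,(x-x(v)),\ \ y(v')+\theta\,(x-x(v'))\,\Big].$$
These intervals are nonempty and move continuously with $\theta$, so their union is an interval.

The sign of $x-x(v)$ is constant on the strip. Hence the infimum of the union is obtained at the same end of $J$ for every $x$, and it traces a line through $\pi(v)$ of slope $\alpha$ or $\beta$. Likewise, the supremum traces a line through $\pi(v')$ of slope $\alpha$ or $\beta$. The closure of the region is therefore an $(\alpha,\beta)$-trapezoid. It lies in $\pi(\sigma)$ because $\pi(\sigma)$ is closed. ∎

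The slopes of the sides in Lemma 5 depend only on $J$, and not on the tetrahedron. Tetrahedra of unrelated shapes can thus be stored together.

## 4 Vertical Ray Shooting with Two Slopes

Fix $\alpha$ and $\beta$. In this section an *object* is a pair $(\sigma,\tau)$, where $\sigma$ is a tetrahedron and $\tau\subseteq\pi(\sigma)$ is an $(\alpha,\beta)$-trapezoid. We require that for any two objects, either the tetrahedra or the trapezoids have disjoint interiors. The tetrahedra need not form a triangulation.

A *shooting query* with a generic point $q$ considers the objects with $\pi(q)\in\tau$. Among their tetrahedra, it reports the first one met by the upward vertical ray from $q$, if there is one. In particular, if one of these tetrahedra contains $q$, then it is reported.

We need a variant of searching in a priority search tree [6, 15]. Let a sequence of objects with real priorities be stored at the leaves of a balanced binary tree. Every node records its *champion*, an object of highest priority in its subtree. Champions can be maintained in $O(\log n)$ time per insertion or deletion.

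**Lemma 6.** *Call an object active if its priority exceeds a given threshold. Suppose that each active object can be classified in constant time as low or high, and that all low objects precede all high ones in the sequence. Then the first high object, if there is one, can be found in $O(\log n)$ time.*

*Proof.* We descend from the root, keeping at most two nodes. In each round we replace each kept node by its children, where a leaf is replaced by itself. Among the resulting nodes we keep the last one with a low champion and the first one with a high champion.

Let $a$ be the first high object, and suppose that it lies in the subtree of one of the resulting nodes, $s$. The champion of $s$ is active, since its priority is at least that of $a$. If this champion is high, then $s$ is kept because no object before $a$ is high. If it is low, then $s$ is kept because no object after $a$ is low. So $a$ is never lost. After $O(\log n)$ rounds all kept nodes are leaves. ∎

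**Proposition 7.** *A set of at most $n$ objects can be stored in $O(\log^2 n)$ space and $O(\log^3 n)$ construction time per object, so that a shooting query takes $O(\log^3 n)$ time and an insertion or deletion takes $O(\log^4 n)$ amortized time.*

*Proof.* We treat the at most four possible pairs $(\gamma,\gamma')$ separately, and report the best of their answers. For one pair, the structure has three levels.

The first level is a segment tree with keys $x_1,x_2$. A node $w$ keeps the objects of $K_w$ for which $J_w\subseteq[x_1,x_2]$. It stores them in a second-level segment tree with key $c$. A node $w'$ of that tree keeps the objects of $K_{w'}$ for which $J_{w'}\subseteq(c,\infty)$.

Suppose that $w'$ keeps some object, and consider the open convex region
$$Z=\{\,x\in J_w,\ \ell_\gamma\in J_{w'}\,\}.$$
Every object kept at $w'$ satisfies $\tau\cap Z=\{\ell_{\gamma'}\le c'\}\cap Z$. The interval $J_w$ is bounded, $J_{w'}$ is bounded below, and $\ell_{\gamma'}=\ell_\gamma+(\gamma-\gamma')x$. Hence $\ell_{\gamma'}$ has a finite infimum $\mu$ on $Z$. We discard the objects with $c'\le\mu$, whose trapezoids miss $Z$.

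The remaining trapezoids all contain the nonempty open set $Z\cap\{\ell_{\gamma'}<\min c'\}$. Their tetrahedra therefore have disjoint interiors, and a vertical line over this set meets all these interiors, in some order. Any two of the tetrahedra are separated by a plane, which cannot be vertical. So their relative order is the same over every point interior to both projections, and it can be computed in constant time. The third level stores the objects in this order, from bottom to top, in the tree of Lemma 6, with priority $c'$.

A query follows the search path of $x(q)$ in the first level. At each node of that path, it follows the search path of $\ell_\gamma(q)$ in the second level. This visits $O(\log^2 n)$ third-level trees, and $\pi(q)\in Z$ for each of them. By $(*)$, every object with $\pi(q)\in\tau$ appears in one of these trees.

Within such a tree, since $q$ is generic, the objects with $\pi(q)\in\tau$ are exactly those with $c'>\ell_{\gamma'}(q)$. Call such an object low if its tetrahedron meets the vertical line through $q$ only below $q$, and high otherwise. The low objects precede the high ones, and the first high object is the answer for this tree. Lemma 6 finds it in $O(\log n)$ time, which proves the query bound.

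For the third level, the parameters $(S,B,U)$ of Lemma 1 are, up to constants, $(1,\log n,\log n)$. Applying the lemma twice gives $(\log n,\log^2 n,\log^3 n)$ and then $(\log^2 n,\log^3 n,\log^4 n)$. ∎

## 5 An Efficient Structure for Dynamic Settings

### 5.1 The Search Structure

The main component is the *slope tree*. This is a segment tree whose objects are the tetrahedra of $\mathcal T$ and whose keys are their edge slopes. Its nodes carry two kinds of structures from Proposition 7.

- Every internal node $w$ has a structure $\mathcal A_w$. It stores each $\sigma\in C_w$ with the trapezoids of $\Phi(\sigma,\{\theta_w\})$.
- Every node $w$ other than the root has a structure $\mathcal B_w$. It stores each $\sigma\in K_w$ with the trapezoids of $\Phi(\sigma,J_w)$.

Lemma 5 applies to $\mathcal B_w$, because a tetrahedron of $K_w$ has no edge slope in $J_w$.

We also store the boundary of the domain. A dictionary of the triangles of $\mathcal T$ tells us which of them belong to only one tetrahedron. Since the domain is convex, the boundary triangles that face upward have projections with disjoint interiors.

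We cut each of these projections at the $x$-coordinate of its middle vertex, and put the pieces in a segment tree keyed by the ends of their $x$-ranges. At a node $w$, the pieces of $K_w$ that span $J_w$ are kept sorted by $y$. The triangles that face downward are handled in the same way. This finds the two boundary points on a generic vertical line in $O(\log^2 n)$ time. By Lemma 1, it costs $O(\log^3 n)$ amortized time per changed triangle.

### 5.2 The Query Algorithm

We first use the boundary structure to test whether $q$ lies in the domain. If it does, let $p$ be the point where the upward ray from $q$ leaves the domain. We then descend the slope tree from the root. At a node $w$ we do the following.

1. Perform a shooting query with $q$ in $\mathcal A_w$ and in $\mathcal B_w$, whenever they exist.
2. If a reported tetrahedron contains $q$, return it.
3. Otherwise, replace $p$ by the lowest of $p$ and the points where the ray enters the reported tetrahedra.
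4. Compute $u(p)$. Continue to the left child if $u(p)<\theta_w$, and to the right child if $u(p)>\theta_w$.

We always know a simplex containing $p$, so step 4 takes constant time. The next lemma shows that it makes the same decision as a comparison with the unknown value $u(q)$.

**Lemma 8.** *Suppose that the algorithm reaches step 4 at an internal node $w$. Then $u(q)$ and $u(p)$ are either both smaller than $\theta_w$ or both larger than $\theta_w$.*

*Proof.* The closed vertical segment $qp$ lies in the domain, and $p\ne q$. By Observation 3, $u$ is continuous on this segment. It therefore suffices to show that $u$ does not take the value $\theta_w$ there.

Suppose that $u(p')=\theta_w$ for some point $p'$ of the segment. If $p'=q$, let $\sigma$ be the tetrahedron containing $q$. Otherwise, let $\sigma$ be a tetrahedron that contains $p'$ together with a piece of the segment immediately below $p'$. In both cases $p'\in\sigma$, and the ray meets $\sigma$ strictly below $p$. Note that $\pi(p')=\pi(q)$.

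By $(*)$, there are two possibilities.

- If $\sigma\in C_w$, then Lemma 5 gives $\pi(q)\in\Phi(\sigma,\{\theta_w\})$. So $\sigma$ was a candidate in the query to $\mathcal A_w$.
- If $\sigma\in K_{w'}$ for a node $w'$ on the path to $w$, then $u(p')=\theta_w\in J_w\subseteq J_{w'}$. Lemma 5 gives $\pi(q)\in\Phi(\sigma,J_{w'})$. So $\sigma$ was a candidate in the query to $\mathcal B_{w'}$.

In either case, a query that has already been performed reported a tetrahedron that the ray meets no later than $\sigma$, and hence strictly below $p$. This tetrahedron does not contain $q$, or the algorithm would have stopped. But then step 3 would have moved $p$ to its entry point or lower, a contradiction. ∎

By Lemma 8 and induction, $u(q)\in J_w$ at every visited node $w$. Suppose that the algorithm reaches a leaf $w$, and let $\sigma$ be the tetrahedron containing $q$. Since $C_w$ is empty, $(*)$ gives $\sigma\in K_{w'}$ for some visited node $w'$. We have $u(q)\in J_{w'}$, so $\pi(q)\in\Phi(\sigma,J_{w'})$ by Lemma 5. The query to $\mathcal B_{w'}$ therefore reports $\sigma$. Thus the algorithm always returns the correct tetrahedron, at the latest in step 2 at the leaf.

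### 5.3 Summary

A query performs $O(\log n)$ shooting queries, each in $O(\log^3 n)$ time.

An update first deletes the old tetrahedra and then inserts the new ones, so the stored tetrahedra have disjoint interiors at all times. The $O(k)$ affected boundary triangles are also deleted first and inserted afterwards. Applying Lemma 1 to the slope tree, with the parameters of Proposition 7, gives our main result.

**Theorem 9.** *A triangulation of a convex domain in $\mathbb R^3$ with at most $n$ tetrahedra can be stored in a deterministic structure of size $O(n\log^3 n)$, built in $O(n\log^4 n)$ time, that answers point location queries in $O(\log^4 n)$ worst-case time. An update of size $k$ takes $O(k\log^5 n)$ amortized time.*

Examples of updates are a flip, the insertion or removal of a vertex, and the displacement of a vertex. The size of each is the number of tetrahedra that it destroys and creates.

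A *convex subdivision* is a finite set of full-dimensional convex polytopes, the *cells*, that meet face to face and have a convex union. The barycentric subdivision cuts a three-dimensional cell with $f$ facets into $O(f)$ tetrahedra. It depends only on the cell, and it agrees on the faces shared with other cells. We obtain the following.

**Corollary 10.** *The bounds of Theorem 9 hold for convex subdivisions in $\mathbb R^3$. Here $n$ bounds the number of facets, and $k$ is the total number of facets of the cells that are removed or added.*

## 6 Point Location in Four Dimensions

Let $\mathcal S$ be a convex subdivision of a polytope $P\subset\mathbb R^4$. Its *size* is its number of flags, that is, of maximal chains of faces. For a triangulation, or a Voronoi diagram of sites in general position, this is proportional to the number of faces.

In this section the fourth axis is vertical, and $\Pi$ denotes the projection to $\mathbb R^3$. We call $\mathcal S$ *acyclic* if no facet is parallel to the vertical axis and the cells can be numbered $c_1,\dots,c_m$ so that the cell below any interior facet has a smaller number than the cell above it.

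Give the region below $P$ the number $0$ and the region above $P$ the number $m+1$. A facet with number $i$ below it and number $j$ above it is *alive* at the indices $k$ with $i\le k<j$. Subdivide all facets barycentrically. Let $\mathcal T_k$ consist of the projections of the resulting tetrahedra in the facets alive at $k$. These facets form the $k$th separating surface [5, 13].

**Lemma 11.** *For $0\le k\le m$, the facets alive at $k$ form the graph of a function on $\Pi(P)$, and $\mathcal T_k$ is a triangulation of $\Pi(P)$. All these triangulations have the same boundary triangles.*

*Proof.* Inside $\Pi(P)\times\mathbb R$, let $A$ be the closed union of the regions numbered at most $k$, and let $A'$ be the closed union of the others. The numbers increase along a generic vertical line. Such a line therefore meets exactly one facet alive at $k$. Taking closures, we see that the alive facets project onto $\Pi(P)$, that $A$ is closed under moving down, and that $A'$ is closed under moving up.

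Consequently $A\cap A'$ meets every vertical line in a convex set. This set is finite, because $A\cap A'$ is contained in finitely many non-vertical facets. So it has at most one point. The alive facets lie in $A\cap A'$, and hence $\Pi$ is injective on their union. An injective affine image of a simplicial complex is a simplicial complex, so $\mathcal T_k$ is a triangulation.

Finally, $P$ has no vertical facet, so it has only one point over each boundary point of $\Pi(P)$. All the graphs agree there. ∎

**Theorem 12.** *An acyclic convex subdivision in $\mathbb R^4$ of size $n$ can be preprocessed in $O(n\log^5 n)$ time into a structure of size $O(n\log^4 n)$ that answers point location queries in $O(\log^6 n)$ time.*

*Proof.* Number the cells by a topological sort. The facets contain $O(n)$ tetrahedra in total, each alive in a range $i\le k<j$. Build one slope tree on the projections of all of them, and one boundary structure.

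Replace each $\mathcal A_w$ and $\mathcal B_w$ by a segment tree on the same tetrahedra, with keys $i$ and $j$. A node $s$ of this tree keeps the tetrahedra of $K_s$ with $J_s\subseteq(i,j)$. It stores them, with their trapezoids, in the structure of Proposition 7. These tetrahedra are alive at a common index, so their interiors are disjoint, as required.

For a given $k$, the nodes on the search path of $k+\frac12$ together keep exactly those tetrahedra of the replaced structure that belong to $\mathcal T_k$. A shooting query restricted to $\mathcal T_k$ thus takes $O(\log^4 n)$ time.

The argument of Section 5.2 now applies to $\mathcal T_k$ without change. It uses only property $(*)$ and the emptiness of $C_w$ at the leaves, and neither is affected by the presence of other tetrahedra in the slope tree. So we can locate $\Pi(q)$ in $\mathcal T_k$ in $O(\log^5 n)$ time. The facet found tells us whether $q$ is above or below the $k$th surface.

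The surfaces rise with $k$, and the region between surfaces $k-1$ and $k$ is the cell $c_k$. A binary search over $k$ therefore finds the cell containing $q$, or shows that $q\notin P$. The additional segment trees multiply the space and construction time of Theorem 9 by $O(\log n)$. ∎

A convex subdivision is *regular* if its cells are the regions of linearity of a convex function. Examples are Voronoi diagrams, power diagrams and Delaunay triangulations. Regular subdivisions are acyclic in every generic direction [9]: when we cross a facet upward, the vertical derivative of the function increases, so we can number the cells by this derivative.

An unbounded diagram can first be clipped to a simplex of symbolically large size. A flag of the clipped diagram is determined by a weakly increasing chain of faces of the diagram and one of faces of the simplex. Clipping therefore increases the size by at most a constant factor.

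**Corollary 13.** *The bounds of Theorem 12 hold for every regular subdivision in $\mathbb R^4$. In particular, if the Voronoi diagram of a set of sites in $\mathbb R^4$ has size $n$, then exact nearest-neighbor queries can be answered in $O(\log^6 n)$ time with $O(n\log^4 n)$ space.*

## 7 Conclusions and Open Problems

We have shown that a convex subdivision of three-dimensional space can be maintained under arbitrary local changes with near-linear space, polylogarithmic amortized update time, and a polylogarithmic bound on every query. The fact that the tetrahedra fit together enters only through the continuity of the slope function and the boundary lookup. Everything else is a search among independent objects with fixed orientations.

We do not claim that the exponents are optimal. For a subdivision that never changes, the structure of [10] is faster and smaller than ours. It is natural to ask whether its $O(\log^2 n)$ query time can be reached with polylogarithmic updates.

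The main question left open concerns higher dimensions. Theorem 12 needs acyclicity, and our argument does not extend to five dimensions. A projected edge has a single slope, which a continuous function can track by binary search. The orientation of a projected face in higher dimensions has several parameters. Does every triangulation of a convex domain in $\mathbb R^d$, for fixed $d$, admit point location with near-linear space and polylogarithmic query time?

## A Segment Trees under Updates

*Proof of Lemma 1.* The *weight* of a node $w$ is the number of keys in $J_w$, counted with multiplicity. When we build a node, we choose a median of these keys as its split value. Each child then has at most half the weight.

An object belongs to $C_w$ only for nodes on the search paths of its keys, and to $K_w$ only for children of such nodes. If the depth is $O(\log n)$, each object thus belongs to $O(\log n)$ sets. This gives the bounds on space and construction time.

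Every node remembers its weight $W$ at the time it was built. It also counts the keys inserted into or deleted from its interval since then. An update changes the $O(\log n)$ affected sets and their secondary structures, in $O(U\log n)$ amortized time.

Afterwards, we take each highest node $w$ whose count exceeds $W/8$ and rebuild its subtree from the objects of $C_w$. The interval $J_w$, the set $K_w$ and the structure for $K_w$ do not change. In particular, a leaf is rebuilt as soon as it receives a key.

Between updates, an internal node has weight at least $7W/8>0$, while each of its children has weight at most $5W/8$. Weights therefore fall by a factor of at least $7/5$ per level, and the depth is $O(\log n)$.

A node that is rebuilt with count $t>W/8$ has weight at most $W+t<9t$. Rebuilding it costs $O(tB\log n)$. We charge $O(B\log n)$ to each of the $t$ key changes. Each key change is counted at $O(\log n)$ nodes, so it is charged $O(B\log^2 n)$ in total. ∎

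## B Degenerate Input

Replace the coordinate $x$ by $x+\varepsilon y+\varepsilon^2z$. This is an invertible linear map, so it preserves the problem. For all sufficiently small $\varepsilon>0$, distinct vertices receive distinct $x$-coordinates.

For a query $q$, take an interior point $o$ of the domain, such as the centroid of a tetrahedron, and use
$$q_\delta=q+\delta\,(o-q)+(\delta^2,\delta^3,\delta^4)$$
instead. This curve lies in no plane, so $q_\delta$ is generic for all sufficiently small $\delta>0$. If $q$ is outside the domain, then so is $q_\delta$. If $q$ is in the domain, then $q_\delta$ is in its interior, and the closed tetrahedron containing $q_\delta$ also contains $q$.

Every geometric decision in our algorithms is the sign of a polynomial of constant degree in a constant number of coordinates. Its sign for $0<\delta\ll\varepsilon\ll1$ can be read off in constant time from its expansion in $\delta$ and $\varepsilon$. A finite sequence of operations makes finitely many decisions. The symbolic run therefore coincides with an actual run for sufficiently small values of the parameters.

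In four dimensions we perturb the query in the same way, with the additional coordinate $\delta^5$. For Corollary 13, we take $(\eta^3,\eta^2,\eta,1)$ as the vertical direction, with $\eta>0$ symbolic. This direction is parallel to no facet.
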